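\documentclass{amsart}
\usepackage{mathptmx, amssymb, enumerate, colonequals, url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\segre{\,\#\,}
\def\to{\longrightarrow}
\def\mapsto{\longmapsto}
\def\divv{\operatorname{div}}
\def\Cl{\operatorname{Cl}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}
\def\id{\operatorname{id}}
\def\fraka{\mathfrak{a}}
\def\frakb{\mathfrak{b}}
\def\frakm{\mathfrak{m}}
\def\frakn{\mathfrak{n}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}
\def\FF{\mathbb{F}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
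\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\calC{\mathcal{C}}
\def\calE{\mathcal{E}}
\def\calL{\mathcal{L}}
\def\calM{\mathcal{M}}
\def\calO{\mathcal{O}}
\def\Kbar{\overline{K}}

\begin{document}
\title[Finite extensions, divisorial algebras, and FFRT]{On finite extensions, divisorial algebras, and finite Frobenius representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a domain $R$ of finite Frobenius representation type has a single module-finite extension that accounts, up to integral dependence, for the solutions in $R^+$ of all systems of linear equations over $R$. It follows that tight closure is contraction from this one extension. If $R$ is normal, we deduce that its divisorial algebras are finitely generated, that its local fundamental groups are finite, and that surface singularities of this type are finite images of smooth germs. The rings need not be $F$-pure or Cohen-Macaulay.
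\end{abstract}
\maketitle

\section{Introduction}

We study the restrictions that finite Frobenius representation type (FFRT) places on the singularities of a ring. The basic examples, due to Smith and Van den Bergh \cite{SV}, are graded direct summands of polynomial rings, and these are $F$-regular. On the other hand, for $\FF$ a perfect field of characteristic $p\ge7$, Singh and Watanabe \cite[Example~5.3]{SW} showed that the Segre product
\[
\FF[x,y,z]/(x^2+y^3-z^p)\ \segre\ \FF[u,v]
\]
is a normal ring with FFRT that is not Cohen-Macaulay. They ask whether such behavior disappears for rings that come from characteristic zero; see also \cite[Question~9.1]{Ma}. Behind these questions is the expectation that normal rings with FFRT resemble log terminal singularities. We prove that the principal finiteness theorems for log terminal singularities do hold for all such rings, in every dimension and every positive characteristic.

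The results have a common source. The hypersurface displayed above has a regular module-finite extension, namely $\FF[x^{1/p},y^{1/p}]$. By flatness, a system of linear equations over the hypersurface acquires no essentially new solutions beyond that extension. Rings with FFRT need not have regular module-finite extensions, but we prove in Theorem~\ref{theorem:main} that a form of this property survives: \emph{if $R$ is a domain with FFRT, there is one module-finite extension $S$ such that, for every homogeneous linear system over $R$, the solutions in the absolute integral closure $R^+$ are integrally dependent on the solutions in $S$.}

The first consequence is that
\[
\fraka^*\ =\ \fraka R^+\cap R\ =\ \fraka S\cap R\qquad\text{for every ideal $\fraka$ of $R$,}
\]
and likewise for all modules, Theorem~\ref{theorem:tight}. Thus tight closure agrees with plus closure for domains with FFRT, and splinters with FFRT are strongly $F$-regular.

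Next, if $R$ is normal, the algebra associated to any finite set of Weil divisors is finitely generated, Theorem~\ref{theorem:fg}. This includes the canonical and anticanonical algebras, and the symbolic Rees algebra of each height one prime. It follows that a normal projective variety having a section ring with FFRT is a Mori dream space, Corollary~\ref{corollary:cox}.

We then prove that normal singularities with FFRT have finite local fundamental group, Theorem~\ref{theorem:pi}, and that in dimension two they are finite images of smooth germs, Theorem~\ref{theorem:surface}. Over the complex numbers, the latter property characterizes log terminal surface singularities. Lastly, we return to the characteristic zero questions of Singh and Watanabe. We do not settle these in general, but note an affirmative answer when the ranks of the Frobenius summands are less than the characteristic.

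The construction of integral extensions by solving Frobenius equations goes back to Hochster and Huneke \cite{HH}. The new step here is to apply it to a generic linear combination of the maps that decompose a Frobenius pushforward. The closest earlier work on tight closure under the FFRT hypothesis is that of Yao \cite{Ya1, Ya2}. Other antecedents are discussed in the relevant sections, and the tools that we need are collected next.

\section{Preliminaries}

Throughout, $R$ is an $F$-finite Noetherian domain of characteristic $p>0$, and $q=p^e$. Such a ring is excellent and has finite dimension, \cite{Ku}. We write $K$ for its fraction field, $\Kbar$ for an algebraic closure, and $R^+$ for the integral closure of $R$ in $\Kbar$.

A \emph{valuation} means a possibly trivial valuation $v\colon\Kbar\to\RR\cup\{\infty\}$. It is a valuation \emph{on} a subring $A$ if it is nonnegative on $A$. For $J\subseteq\Kbar$, set $v(J)\colonequals\inf\{v(y)\mid y\in J\}$. Let $A$ be a Noetherian ring with $R\subseteq A\subseteq\Kbar$. Each prime of $A$ is the center of a valuation on $A$, and an element $g$ of the fraction field of $A$ lies in the integral closure $\overline{J}$ of a fractional ideal $J$ precisely if $v(g)\ge v(J)$ for all valuations on $A$; see \cite[Chapter~6]{HS}. Also, over any valued field, if $Z^n+a_1Z^{n-1}+\dots+a_n$ has roots $z_1,\dots,z_n$, then
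\[
\min_i v(z_i)\ =\ \min_i v(a_i)/i.\tag{$*$}
\]

An additive map $\Phi$ is \emph{$p$-linear} if $\Phi(ax)=a^p\Phi(x)$. For the following, see \cite[\S14]{Mu}:

\begin{theorem}[Hasse-Witt]
\label{theorem:HW}
Let $\Phi$ be a $p$-linear endomorphism of a finite-dimensional vector space over an algebraically closed field of characteristic $p$. Then the space is a direct sum of two $\Phi$-stable subspaces, one on which $\Phi$ is nilpotent, and one that has a basis of vectors fixed by $\Phi$.
\end{theorem}

We also need a case of the uniform Artin-Rees theorem, \cite[Theorem~4.12]{Hu}:

\begin{theorem}[Huneke]
\label{theorem:Huneke}
Let $f$ be an element of an $F$-finite Noetherian ring $R$. There is an integer $l$ such that $\fraka^n\cap fR\subseteq f\fraka^{n-l}$ for each ideal $\fraka$ and each $n\ge l$.
\end{theorem}

We say that $R$ has \emph{FFRT} if there is a finitely generated $R$-module $G$ such that each $R^{1/q}$ is a direct summand of a finite direct sum of copies of $G$. This is the definition of \cite{SV} when the Krull-Schmidt theorem holds. It passes to localizations, strict Henselizations, and completions. We use it in the following form:

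\begin{lemma}
\label{lemma:M}
Suppose $R$ has FFRT. Then, for some $j\ge0$, the module
\[
M\colonequals R\oplus R^{1/p}\oplus\dots\oplus R^{1/p^j}
\]
has additive endomorphisms $\phi_1,\dots,\phi_s$ and $\psi_1,\dots,\psi_s$ such that
\[
\phi_i(ax)=a^p\phi_i(x),\qquad\psi_i(a^px)=a\psi_i(x),\qquad\sum_i\phi_i\psi_i=\id_M,
\]
where $a\in R$ and $x\in M$.
\end{lemma}

\begin{proof}
Write $M_j$ for the displayed module, and let $G$ be as in the definition. The maps that factor through a finite sum of copies of $M_j$ form an $R$-submodule of $\End_R(G)$. These submodules increase with $j$, so we may choose $j$ for which $M_j$ and $M_{j+1}$ give the same one. Now $M_{j+1}$ is the image of an idempotent matrix over $\End_R(G)$. The entries of this matrix factor through $M_{j+1}$, and hence through sums of copies of $M=M_j$. Thus $M_{j+1}$, and with it the Frobenius pushforward $F_*M$, is a direct summand of some $M^{\oplus s}$. Take $\psi_i$ and $\phi_i$ to be the components of the inclusion and the retraction.
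\end{proof}

We regard $R$ as the first summand of $M$. For a word $w=(i_1,\dots,i_e)$ of length $|w|=e$, set $\phi_w\colonequals\phi_{i_1}\cdots\phi_{i_e}$ and $\psi_w\colonequals\psi_{i_e}\cdots\psi_{i_1}$. These are $R$-linear maps $M\to F^e_*M$ and $F^e_*M\to M$ respectively, and
\begin{equation}
\label{equation:id}
\sum_{|w|=e}\phi_w\psi_w\ =\ \id_M.
\end{equation}

\section{Finite extensions}

Let $E$ be a finitely generated $R$-module. Each $R$-linear map $h\colon E\to\Kbar$ extends to a linear form on $E\otimes_R\Kbar$. For $\xi\in E\otimes_R\Kbar$ and a ring $A$ with $R\subseteq A\subseteq R^+$, set
\[
I_A(\xi)\colonequals\{h(\xi)\mid h\in\Hom_R(E,A)\}.
\]
This is an $A$-submodule of $\Kbar$, and is finitely generated if $A$ is module-finite over $R$.

\begin{theorem}
\label{theorem:main}
Let $R$ be an $F$-finite domain with FFRT. Then there is a normal domain $S$ with $R\subseteq S\subseteq R^+$, module-finite over $R$, such that
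\[
v\big(I_{R^+}(\xi)\big)\ =\ v\big(I_S(\xi)\big)
\]
for each finitely generated $R$-module $E$, each $\xi\in E\otimes_R\Kbar$, and each valuation $v$ on $R$.
\end{theorem}

A presentation of $E$ identifies $\Hom_R(E,A)$ with the solutions in $A$ of a homogeneous linear system over $R$, and each such system arises in this way. For instance, the theorem implies that $(\fraka R^+:_{R^+}\frakb)$ is integral over $(\fraka S:_S\frakb)R^+$ for all ideals $\fraka$ and $\frakb$ of $R$.

The ring $S$ comes from a formula for the growth of the words $\phi_w$. Extend each $\phi_i$ to a $p$-linear endomorphism of $M\otimes_R\Kbar$. Fix $m_1,\dots,m_r\in M$ that form a basis of this space, and for $x=\sum x_jm_j$ set $v(x)\colonequals\min_j v(x_j)$.

\begin{proposition}
\label{proposition:growth}
There is a finite set $\calL$ of $R$-linear maps $M\to R^+$ such that, for each valuation $v$ and each $x\in M\otimes_R\Kbar$, one has
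\[
\lim_{e\rightarrow\infty}\ \frac{1}{p^e}\min_{|w|=e}v\big(\phi_w(x)\big)\ =\ \min_{\lambda\in\calL}v\big(\lambda(x)\big).
\]
\end{proposition}

\begin{proof}
Let $t=t_1,\dots,t_s$ be indeterminates, and $\Omega$ an algebraic closure of $\Kbar(t)$. Consider the $p$-linear endomorphism
\[
\Phi\colonequals t_1\phi_1+\dots+t_s\phi_s
\]
of $M\otimes_R\Omega$. Let $\calM$ be the set of linear forms $\mu$ on this space that satisfy $\mu(\Phi(y))=\mu(y)^p$ for all $y$. In terms of Theorem~\ref{theorem:HW}, these are the forms that vanish on the nilpotent part and take values in $\FF_p$ on the fixed basis $b_1,\dots,b_n$ of the other part. Hence $\calM$ is the $\FF_p$-span of the coordinate functions $\mu_1,\dots,\mu_n$, and is finite.

Given $v$, let $v'$ be an extension to $\Omega$ of the Gauss valuation on $\Kbar(t)$, which assigns to a polynomial the least value of its coefficients. For $x\in M\otimes_R\Kbar$ one has
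\[
\Phi^e(x)\ =\sum_{w=(i_1,\dots,i_e)}t_{i_1}t_{i_2}^{p}\cdots t_{i_e}^{p^{e-1}}\phi_w(x).
\]
Distinct words give distinct monomials, so $v'(\Phi^e(x))=\min_{|w|=e}v(\phi_w(x))$. On the other hand, $\Phi^e(x)=\sum\mu_i(x)^{p^e}b_i$ for $e\gg0$. A change of basis alters the value of a vector by a bounded amount, so the limit in the proposition exists and equals
\begin{equation}
\label{equation:limit}
\min_{\mu\in\calM}v'\big(\mu(x)\big).
\end{equation}

It remains to specialize $t$, independently of $v$ and $x$. For $y\in M$ and $\mu\in\calM$, the powers $\mu(y)^{p^e}=\mu(\Phi^e(y))$ all lie in the Noetherian $R[t]$-module $\mu(M\otimes_RR[t])$. One of them is therefore an $R[t]$-linear combination of its predecessors, so $\mu(y)$ lies in the integral closure $R[t]^+$ of $R[t]$ in $\Omega$. The automorphisms of $\Omega$ over $K(t)$ commute with $\Phi$, and hence permute the vectors $(\mu(m_1),\dots,\mu(m_r))$ for $\mu\in\calM$. Thus, for a suitable power $q_0$ of $p$, the polynomial
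\begin{equation}
\label{equation:P}
\prod_{\mu\in\calM}\Big(Z-\sum_j\mu(m_j)X_j\Big)^{q_0}\ =\ Z^d+\sum_{i=1}^d a_i(t,X)Z^{d-i}
\end{equation}
in $X_1,\dots,X_r,Z$ has coefficients in $K(t)$. These are integral over $K[t]$, so $a_i\in K[t,X]$.

Let $\FF_0\subseteq R^+$ be a finite field whose cardinality exceeds the degree in $t$ of each $a_i$. For each $\gamma\in\FF_0^s$, extend the $R$-algebra map $R[t]\to R^+$ with $t\mapsto\gamma$ to a homomorphism $\theta_\gamma\colon R[t]^+\to R^+$. Set
\[
\calL\colonequals\{\theta_\gamma\circ\mu|_M\ \mid\ \gamma\in\FF_0^s,\ \mu\in\calM\}.
\]
After inverting the nonzero elements of $R$, the map $\theta_\gamma$ agrees on $K[t]$ with evaluation at $\gamma$. Apply it to~\eqref{equation:P}, and then substitute the coordinates of $x$ for $X$. This shows that the roots of $Z^d+\sum a_i(\gamma,x)Z^{d-i}$ are the values at $x$ of the forms $\theta_\gamma\circ\mu|_M$. By interpolation, the coefficients of $a_i(t,x)\in\Kbar[t]$ and its values on $\FF_0^s$ span the same $\FF_0$-vector space. Using~$(*)$ twice, we obtain
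\[
\min_{\mu\in\calM}v'\big(\mu(x)\big)\ =\ \min_i\frac{v'(a_i(t,x))}{i}\ =\ \min_{\gamma,\,i}\frac{v(a_i(\gamma,x))}{i}\ =\ \min_{\lambda\in\calL}v\big(\lambda(x)\big).
\]
In view of~\eqref{equation:limit}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $S$ be the normalization of the $R$-algebra generated by the modules $\lambda(M)$ for $\lambda\in\calL$. It is module-finite since $R$ is excellent. Fix $E$, $\xi$, and $v$. We must show that each $h\in\Hom_R(E,R^+)$ satisfies
\begin{equation}
\label{equation:goal}
v\big(h(\xi)\big)\ \ge\ v\big(I_S(\xi)\big).
\end{equation}

Suppose first that $h(E)\subseteq R^{1/q}$ for some $q=p^e$, and hence for all larger $q$. Let $g_1,\dots,g_n$ generate $\Hom_R(E,M)$. For $|w|=e$, the map $z\mapsto\psi_w(h(z)^q)$ from $E$ to $M$ is $R$-linear, so it equals $\sum_j a_{wj}g_j$ for some $a_{wj}\in R$. By~\eqref{equation:id},
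\[
h(z)^q\ =\ \sum_{|w|=e}\ \sum_j a_{wj}^q\,\phi_w\big(g_j(z)\big)\qquad\text{for }z\in E.
\]
Both sides are $q$-linear in $z$, so this also holds in $M\otimes_R\Kbar$ for $z=\xi$. Writing $u\in M$ for the generator $1$ of the first summand, we get
\[
q\,v\big(h(\xi)\big)+v(u)\ \ge\ \min_j\min_{|w|=e}v\big(\phi_w(g_j(\xi))\big).
\]
Divide by $q$ and let $q$ tend to infinity. Proposition~\ref{proposition:growth} gives $v(h(\xi))\ge\min_{j,\lambda}v(\lambda g_j(\xi))$. Since each $\lambda g_j$ maps $E$ to $S$, this proves~\eqref{equation:goal} in the present case.

In general, $h(E)$ lies in a module-finite extension $A\subseteq R^+$. Choose $b_i\in A$ forming a basis of $A\otimes_RK$. Clearing denominators in the dual basis gives $\beta_i\in\Hom_R(A,R)$ and a nonzero $c\in R$ with $cy=\sum b_i\beta_i(y)$ for all $y\in A$. The maps $h_i(z)\colonequals\beta_i(h(z)^q)^{1/q}$ from $E$ to $R^{1/q}$ are $R$-linear, and
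\[
c^{1/q}h\ =\ \sum_i b_i^{1/q}h_i.
\]
By the first case, $v(c)/q+v(h(\xi))\ge v(I_S(\xi))$ for each $q$, and~\eqref{equation:goal} follows.
\end{proof}

From now on, $S$ denotes a ring as in Theorem~\ref{theorem:main}, and $L$ its fraction field.

\begin{example}
\label{example:regular}
Suppose $R$ has a regular module-finite extension $A\subseteq R^+$. Since $A^{1/q}$ is flat over $A$, one has $I_{R^{1/q}}(\xi)\subseteq I_{A^{1/q}}(\xi)=I_A(\xi)A^{1/q}$. The last paragraph of the proof then shows that the conclusion of the theorem holds with $S=A$. We prove a converse in dimension two in Theorem~\ref{theorem:surface}.
\end{example}

\section{Tight closure}

An element $u$ of an $R$-module $Q$ lies in the tight closure $0^*_Q$ if there is a nonzero $c\in R$ such that $c^{1/q}\otimes u=0$ in $R^{1/q}\otimes_RQ$ for all $q\gg0$. The tight closure of any other submodule is computed in the quotient. Smith \cite{Sm} proved that $\fraka^*=\fraka R^+\cap R$ for parameter ideals, and Brenner \cite{Br} proved this for homogeneous ideals of finite colength in two-dimensional standard graded normal domains over finite fields. The equality fails in general by Brenner and Monsky \cite{BM}, since tight closure does not commute with localization. Yao \cite{Ya1} showed that this obstruction is absent for rings with FFRT. Blickle, Schwede, and Tucker \cite{BST} showed that the parameter test module is always computed by a single finite extension. Under the FFRT hypothesis, one extension suffices for all modules at once:

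\begin{theorem}
\label{theorem:tight}
Let $R$ be an $F$-finite domain with FFRT. For each $R$-module $Q$, one has
\[
0^*_Q\ =\ \ker\big(Q\to S\otimes_RQ\big)\ =\ \ker\big(Q\to R^+\otimes_RQ\big).
\]
In particular, $\fraka^*=\fraka S\cap R=\fraka R^+\cap R$ for each ideal $\fraka$.
\end{theorem}

\begin{proof}
Suppose $1\otimes u=0$ in $A\otimes_RQ$ for a module-finite extension $A\subseteq R^+$. Choose $\beta\in\Hom_R(A,R)$ with $\beta(1)\neq0$. Applying the maps $y\mapsto\beta(y^q)^{1/q}$ shows that $u\in0^*_Q$. It remains to prove that each $u\in0^*_Q$ maps to zero in $S\otimes_RQ$.

Say $c\otimes u=0$ in $F^e_*R\otimes_RQ$ for $e\ge e_0$, where $c\neq0$. We first reduce to the case that $Q$ is finitely generated; compare \cite{Ya2}. The elements $\psi_w(c)$ with $|w|\ge e_0$ satisfy $\psi_w(c)\otimes u=0$ in $M\otimes_RQ$. They generate a Noetherian submodule of $M$, so these relations all hold in $M\otimes_RQ'$ for one finitely generated submodule $Q'$ containing $u$. By~\eqref{equation:id}, for $e\ge e_0$ the element $c\otimes u$ vanishes in $F^e_*M\otimes_RQ'$, and hence in its summand $F^e_*R\otimes_RQ'$. We may thus replace $Q$ by $Q'$.

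Write $Q$ as the cokernel of a matrix $\alpha$, and lift $u$ to a vector $\tilde{u}$. Let $E$ be the cokernel of the transpose of the matrix $(\tilde{u}\mid\alpha)$, and $\xi\in E$ the image of the first basis vector. Then $\Hom_R(E,A)$ consists of the solutions in $A$ of $y_0\tilde{u}+\alpha y=0$, so $I_A(\xi)$ is the annihilator of $1\otimes u\in A\otimes_RQ$. In particular, $c^{1/q}\in I_{R^+}(\xi)$ for $q\gg0$. By Theorem~\ref{theorem:main}, $v(I_S(\xi))=0$ for each valuation $v$ on $S$. The ideal $I_S(\xi)$ is thus contained in no prime, and equals $S$.
\end{proof}

Recall that $R$ is \emph{strongly $F$-regular} if $0^*_Q=0$ for all $Q$, and is a \emph{splinter} if it is a direct summand of each module-finite extension. These notions agree for $\QQ$-Gorenstein rings by Singh \cite{Si}, and more generally when the anticanonical algebra is Noetherian, see \cite{CEMS}. Since pure module-finite extensions split, we obtain:

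\begin{corollary}
An $F$-finite domain $R$ with FFRT is strongly $F$-regular if and only if it is a splinter, if and only if the inclusion $R\subseteq S$ splits. \qed
\end{corollary}

\section{Divisorial algebras}

Divisorial algebras over log terminal singularities of characteristic zero are finitely generated by Birkar, Cascini, Hacon, and McKernan \cite{BCHM}. The analogue for strongly $F$-regular rings is stated as a conjecture in \cite[\S1]{AHP}, where it is explained that the three-dimensional case follows from the minimal model program. We prove finite generation for rings with FFRT, where neither Frobenius splitting nor vanishing of local cohomology is available.

In this section, $R$ is normal and has FFRT. For a Weil divisor $D$ and a valuation $v$ on $R$, set
\[
R(D)\colonequals\{g\in K^\times\mid\divv(g)+D\ge0\}\cup\{0\}\quad\text{ and }\quad\sigma_v(D)\colonequals\inf_{n\ge1}\frac{v(R(nD))}{n}.
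\]
By subadditivity, the infimum is a limit. Hence $\sigma_v(nD)=n\sigma_v(D)$ for $n\ge1$, and $\sigma_v(D+D')\le\sigma_v(D)+\sigma_v(D')$. We first show that the infimum is attained in a degree that is independent of $D$ and $v$:

\begin{proposition}
\label{proposition:N}
Set $N\colonequals[L:K]!$. Then $\sigma_v(D)=v(R(ND))/N$ for each Weil divisor $D$ and each valuation $v$ on $R$. Consequently,
\[
R(nND)\ =\ \overline{R(ND)^n}\qquad\text{for each }n\ge1,
\]
and $ND$ is Cartier whenever $D$ is $\QQ$-Cartier.
\end{proposition}

\begin{proof}
Take $E\colonequals R(-D)$ and $\xi\colonequals1\in K=E\otimes_RK$, so that
\[
I_A(\xi)\ =\ \{y\in\Kbar\mid yR(-D)\subseteq A\}.
\]
If $g\in R(nD)$, then $g^{1/n}\in I_{R^+}(\xi)$. Theorem~\ref{theorem:main} gives $\sigma_v(D)\ge v(I_S(\xi))$.

Next, let $y\in I_S(\xi)$, and let $Z^d+a_1Z^{d-1}+\dots+a_d$ be its characteristic polynomial for the extension $L/K$. For each $b\in R(-D)$, the element $by$ is integral over $R$, so $b^ia_i\in R$. Localizing at height one primes shows that $a_i\in R(iD)$, and so $a_i^{N/i}\in R(ND)$. By $(*)$, it follows that $v(y)\ge v(R(ND))/N$. Thus
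\[
\sigma_v(D)\ \ge\ v(I_S(\xi))\ \ge\ v(R(ND))/N\ \ge\ \sigma_v(D).
\]
The second assertion follows by the valuative criterion, since divisorial ideals are integrally closed. If $R(nND)$ is invertible, it has no proper reduction, so it equals $R(ND)^n$; then $R(ND)$ is invertible as well.
\end{proof}

To treat several divisors at once, we use \emph{small modifications}. These are projective birational morphisms $Y\to\Spec R$, with $Y$ normal, that contract no divisor. Weil divisors on $Y$ and on $\Spec R$ may be identified, and $H^0(Y,\calO_Y(D))=R(D)$.

For each $D$, the normalized blowup $Y_D$ of $R(ND)$ is a small modification, by the argument of \cite[Lemma~6.2]{KM}. Indeed, $\calO(1)\colonequals R(ND)\calO_{Y_D}$ is ample, and the global sections of $\calO(n)$ form the module $R(nND)$ by Proposition~\ref{proposition:N}. If $V$ were a contracted prime divisor, the strictly larger sheaf $\calO(n)\otimes\calO_{Y_D}(V)$ would have these same sections, and so could not be globally generated for any $n\ge1$.

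\begin{lemma}
\label{lemma:small}
\begin{enumerate}[\ \rm(i)]
\item If $\Spec A$ is an affine open subset of a small modification of $\Spec R$, then $A$ has FFRT.
\item For each nonzero $f\in R$ there is an integer $C>0$ such that $f\notin\overline{\frakn^C}$ for each local ring $(A,\frakn)$ of each small modification of $\Spec R$.
\end{enumerate}
\end{lemma}

\begin{proof}
In either case, $A$ is $F$-finite, and $A=\bigcap R_\frakq$ for some set of height one primes $\frakq$ of $R$. With the notation of Lemma~\ref{lemma:M}, set
\[
M_A\colonequals\bigcap M_\frakq\ =\ A\oplus A^{1/p}\oplus\dots\oplus A^{1/p^j}.
\]
The maps $\phi_i$ and $\psi_i$, and the elements of $\Lambda\colonequals\End_R(M)$, extend to $M\otimes_RK$ and preserve each $M_\frakq$. Hence they preserve $M_A$. It follows that $F_*M_A$ is a direct summand of $M_A^{\oplus s}$, which proves (i).

For (ii), set $\frakp\colonequals\frakn\cap R$, and suppose that $\Lambda$ is generated by $k$ elements as an $R$-module. We claim that
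\begin{equation}
\label{equation:bracket}
g\in R\cap\frakn^{[q]}\quad\text{ implies }\quad g^k\in\frakp^{[q]}R_\frakp.
\end{equation}
Let $J$ be the two-sided ideal of elements $\alpha\in\Lambda_\frakp$ with $\alpha(M_A)\subseteq\frakn M_A$, and let $v$ be a valuation on $A$ with center $\frakn$. By the determinant trick, each $\alpha\in J$ satisfies a monic polynomial with lower coefficients in $\frakn$, so its eigenvalues have positive value. The characteristic polynomial of $\alpha$ has coefficients in the normal ring $R_\frakp$, so its lower coefficients lie in $\frakp R_\frakp$. Thus the image of $J$ is a nil ideal of $\Lambda_\frakp/\frakp\Lambda_\frakp$. This algebra has dimension at most $k$ over a field, so $J^k\subseteq\frakp\Lambda_\frakp$.

If $g\in R\cap\frakn^{[q]}$, then $\psi_wg\phi_{w'}\in J$ for all words $w,w'$ of length $e$. Inserting~\eqref{equation:id} between the factors of $g^k$ shows that $\psi_wg^k\phi_{w'}\in J^k$. Therefore
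\[
g^k\id_M\ =\ \sum_{w,w'}\phi_w\,(\psi_wg^k\phi_{w'})\,\psi_{w'}
\]
maps $M_\frakp$ into $\frakp^{[q]}M_\frakp$. Since $R$ is a summand of $M$, this proves~\eqref{equation:bracket}.

Now suppose $f\in\overline{\frakn^C}$. There is an integer $a$ with $f^{n+a}\in\frakn^{Cn}$ for all $n$. Set $d\colonequals\dim R$, so that $\dim A\le d$. After a faithfully flat extension that makes the residue field infinite, $\frakn$ has a reduction with $d$ generators; hence there is an integer $b$ with $\frakn^{dq+b}\subseteq\frakn^{[q]}$ for all $q$. Thus $f^{n_q}\in\frakn^{[q]}$ for integers $n_q$ with $\lim n_q/q=d/C$. By~\eqref{equation:bracket}, $f^{kn_q}\in\frakp^qR_\frakp$. Let $l$ be as in Theorem~\ref{theorem:Huneke}. Cancelling one factor of $f$ at a time gives $q\le lkn_q$, and so $C\le dkl$. Hence $C\colonequals dkl+1$ has the required property.
\end{proof}

\begin{theorem}
\label{theorem:fg}
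Let $R$ be an $F$-finite normal domain with FFRT, and let $D_1,\dots,D_\rho$ be Weil divisors on $\Spec R$. Then the $R$-algebra
\[
\bigoplus_{(n_1,\dots,n_\rho)\in\ZZ^\rho}R(n_1D_1+\dots+n_\rho D_\rho)\,T_1^{n_1}\cdots T_\rho^{n_\rho}
\]
is finitely generated. In particular, the symbolic Rees algebra of each ideal of pure height one is Noetherian.
\end{theorem}

\begin{proof}
Set $\Gamma\colonequals\ZZ^\rho$, and regard its elements as divisors. Give $\Gamma_\RR$ the $\ell^1$ norm, and fix a nonzero $f\in R$ with $\divv(f)\pm D_i\ge0$ for all $i$. Then $f^{\|D\|}\in R(D)$ for each $D\in\Gamma$. It follows that each $\sigma_v$ extends to a subadditive, positively homogeneous function on $\Gamma_\RR$ with
\begin{equation}
\label{equation:lipschitz}
|\sigma_v(D)-\sigma_v(D')|\ \le\ \|D-D'\|\,v(f).
\end{equation}
Call a cone \emph{linear} if it is generated by finitely many elements of $\Gamma$, and $\sigma_v$ is linear on it for every valuation $v$ on $R$. We claim that $\Gamma_\RR$ is a finite union of linear cones.

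Granting this, let $B$ be the subalgebra generated over $R$ by the modules $R(NG)T^{NG}$, where $G$ runs over the generators of these cones. Each $D\in\Gamma$ lies in one of the cones, so $mD=\sum n_iNG_i$ for its generators $G_i$, with $m>0$ and $n_i\in\NN$. For $g\in R(D)$, Proposition~\ref{proposition:N} gives
\[
v(g^m)\ \ge\ \sigma_v(mD)\ =\ \sum n_i\,v(R(NG_i))
\]
for all $v$. Thus $g^m$ is integral over $\prod R(NG_i)^{n_i}$, and $gT^D$ is integral over $B$. The algebra in the theorem therefore lies in the integral closure of the excellent domain $B$ in $K(T_1,\dots,T_\rho)$, which is a finite extension of its fraction field. Hence it is module-finite over $B$.

We prove the claim by induction on $\rho$, for all rings as in the theorem; the case $\rho=0$ is trivial. By compactness of the unit sphere, it suffices to cover a neighborhood of a given nonzero $\Delta\in\Gamma_\RR$ by finitely many linear cones. As in \cite{BCHM}, we use Diophantine approximation. Let $W$ be the smallest rational subspace containing $\Delta$. With $C$ as in Lemma~\ref{lemma:small}~(ii), set
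\[
n\colonequals\dim W+1\qquad\text{ and }\qquad\varepsilon\colonequals1/(2nNC).
\]
By Kronecker's theorem, the ray through $\Delta$ has dense image in $W/(W\cap\Gamma)$. We may hence find $G_1,\dots,G_n\in W\cap\Gamma$ and real numbers $r_i>0$ such that the vectors $G_i-r_i\Delta$ have norm less than $\varepsilon$, and are the vertices of a simplex in $W$ with $0$ in its interior. Then $\Delta$ is a combination of the $G_i$ with positive coefficients. By the minimality of $W$, the $G_i$ span $W$, so the cone $\calC$ that they generate is a neighborhood of $\Delta$ in $W$.

Set $G\colonequals\sum G_i$ and $Y\colonequals Y_G$. Consider the ideal sheaf
\[
\fraka\colonequals R(NG_1)\cdots R(NG_n)\cdot\big(R(NG)\calO_Y\big)^{-1}\ \subseteq\ \calO_Y.
\]
If $(A,\frakn)$ is a local ring of $Y$ and $v$ is a valuation on $A$, then~\eqref{equation:lipschitz} gives
\[
v(\fraka A)\ =\ N\Big(\sum\sigma_v(G_i)-\sigma_v(G)\Big)\ \le\ 2nN\varepsilon\,v(f)\ =\ v(f)/C.
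\]
If $\fraka A$ were contained in $\frakn$, we would have $f\in\overline{\frakn^C}$, contrary to Lemma~\ref{lemma:small}. Thus $\fraka=\calO_Y$. Each $R(NG_i)\calO_Y$ is therefore invertible, and equals $\calO_Y(NG_i)$ since $Y$ is small.

Cover $Y$ by finitely many affine open sets $\Spec A_j$. By properness, each valuation $v$ on $R$ is a valuation on some $A_j$. Write $\sigma^j_v$ for the analogue of $\sigma_v$ over $A_j$, so that $\sigma^j_v\le\sigma_v$. By the preceding paragraph, $\sigma^j_v(G_i)=\sigma_v(G_i)$, and $\sigma^j_v$ is linear on $W$. Subadditivity then gives
\[
\sigma^j_v(D+D')\ =\ \sigma^j_v(D)+\sigma^j_v(D')\qquad\text{for }D\in W\text{ and }D'\in\Gamma_\RR.
\]

Let $\Gamma'$ be a complement to $W\cap\Gamma$ in $\Gamma$. By Lemma~\ref{lemma:small}~(i), the inductive hypothesis applies to $\Gamma'$ and each $A_j$. Taking a common refinement, we cover $\Gamma'_\RR$ by finitely many rational simplicial cones on which all the $\sigma^j_v$ are linear. Let $\calC'$ be one of them, with linearly independent generators $H_i\in\Gamma'$. By Proposition~\ref{proposition:N}, after replacing the $H_i$ by multiples, $\sigma^j_v(H_i)=v(A_j(H_i))$ for all $i$, $j$, and $v$. Choose $m>0$ such that $\calO_Y(H_i+mNG)$ is globally generated for each $i$. For each valuation $v$ on $A_j$, we then have
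\[
\sigma_v(H_i+mNG)\ \le\ v\big(R(H_i+mNG)\big)\ =\ v\big(A_j(H_i+mNG)\big)\ =\ \sigma^j_v(H_i+mNG).
\]
Let $\calC''$ be the cone generated by the $G_i$ and the $H_i+mNG$. The function $\sigma^j_v$ is linear on $\calC''$, is bounded above by $\sigma_v$, and agrees with $\sigma_v$ at the generators. Since $\sigma_v$ is subadditive, the two agree on $\calC''$. Hence $\calC''$ is linear.

Finally, a point near $\Delta$ has the form $\Delta'+\sum b_iH_i$ for one of the cones $\calC'$, where $\Delta'\in W$ is near $\Delta$ and the $b_i\ge0$ are small. It equals
\[
\Big(\Delta'-mN\sum b_iG\Big)+\sum b_i(H_i+mNG),
\]
and the first term lies in $\calC$. The finitely many cones $\calC''$ thus cover a neighborhood of $\Delta$.
\end{proof}

For an ample $\QQ$-divisor $H$ on a normal projective variety $X$, we write $\varGamma_*(X,H)$ for the section ring $\bigoplus_{n\ge0}H^0(X,\calO_X(nH))T^n$.

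\begin{corollary}
\label{corollary:cox}
Let $X$ be a normal projective variety over an algebraically closed field of positive characteristic. If $\varGamma_*(X,H)$ has FFRT for some ample $\QQ$-divisor $H$, then the divisor class group and the Cox ring of $X$ are finitely generated.
\end{corollary}

That is, $X$ is a Mori dream space as in \cite{HK}, though it need not be $\QQ$-factorial.

\begin{proof}
We may assume that $\dim X>0$. Set $R\colonequals\varGamma_*(X,H)$. Prime divisors on $X$ correspond to homogeneous height one primes of $R$. This gives a homomorphism $D\mapsto\tilde{D}$ between the groups of Weil divisors such that
\[
R(\tilde{D})\ =\ \bigoplus_{n\in\ZZ}H^0(X,\calO_X(D+nH))T^n;
\]
see \cite[\S1]{Wa}. For a finitely generated group $\Gamma$ of Weil divisors on $X$, the ring $\bigoplus_{D\in\Gamma}H^0(X,\calO_X(D))$ is the part of $\bigoplus_{D\in\Gamma}R(\tilde{D})$ of degree zero in $T$. It is thus finitely generated by Theorem~\ref{theorem:fg}, and it remains to show that $\Cl(X)$ is finitely generated.

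Weil divisors modulo algebraic equivalence form a finitely generated group by the theorem of the base, see \cite{Ka}. The algebraically trivial classes are generated by divisors $D=Z(\delta)$, where $\delta$ is a divisor of degree zero on a smooth projective curve $C$, and $Z\subset C\times X$ is a prime divisor that dominates $C$. We show that these are principal. By Riemann-Roch, there is a divisor $\delta_0$ on $C$ such that $n\delta+\delta_0$ is linearly equivalent to an effective divisor for every $n\in\ZZ$. Hence there is an integer $a$ with $H^0(X,\calO_X(nD+aH))\neq0$ for every $n\in\ZZ$.

Let $v$ be a valuation extending the order of vanishing in $T$. Then $v(R(n\tilde{D}))\le a$ for all $n$, so $\sigma_v(\pm\tilde{D})\le0$. By Proposition~\ref{proposition:N}, each of $R(\pm N\tilde{D})$ has a nonzero homogeneous element of degree at most zero. Their product lies in $R$, so both have degree zero. Thus $ND$ and $-ND$ are both equivalent to effective divisors, and $ND$ is principal. Since the Jacobian of $C$ is a divisible group, each $Z(\delta)$ is principal.
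\end{proof}

\begin{remark}
Let $R$ be a normal domain with FFRT, essentially of finite type over an $F$-finite field. Its anticanonical algebra is Noetherian by Theorem~\ref{theorem:fg}. Under this hypothesis, \cite[Theorem~B]{CEMS} states that the $F$-jumping numbers of each ideal are rational and have no limit points. For earlier results in the graded case, see \cite{TT}.
\end{remark}

The uniformity in Theorem~\ref{theorem:main} can fail even when each divisorial algebra is Noetherian:

\begin{example}
Let $R$ be the homogeneous coordinate ring of a smooth plane cubic over $\overline{\FF}_p$. The class group of $R$ is torsion, so its divisorial algebras are finitely generated. However, the Cartier indices of Weil divisors are unbounded. The proof of Proposition~\ref{proposition:N} thus shows that no module-finite extension of $R$ has the property in Theorem~\ref{theorem:main}.
\end{example}

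\section{Fundamental groups and surface singularities}

Local \'etale fundamental groups are finite for log terminal singularities of characteristic zero by Xu \cite{Xu}, and for strongly $F$-regular rings by Carvajal-Rojas, Schwede, and Tucker \cite{CST}. For rings with FFRT, all the relevant covers are dominated by $S$:

\begin{theorem}
\label{theorem:pi}
Let $R$ be a strictly Henselian $F$-finite normal local domain with FFRT, and let $U\subseteq\Spec R$ be an open set whose complement has codimension at least two. Then the \'etale fundamental group of $U$ is finite, of order dividing $[L:K]$.
\end{theorem}

\begin{proof}
Let $K'\subseteq\Kbar$ be the function field of a connected finite \'etale Galois cover of $U$, with group $G$. It suffices to prove that $K'\subseteq L$. Let $E$ and $S'$ be the integral closures of $R$ in $K'$ and $LK'$ respectively. The elements of $G$ form a basis for the dual of $E\otimes_R\Kbar$; let $\{\xi_g\}$ be the dual basis. Each height one prime $\frakq$ of $S'$ lies over a point of $U$, so $E\otimes_RS'_\frakq\cong\prod_GS'_\frakq$ contains the elements $\xi_g$. Since $S'$ is normal, $h(\xi_g)\in S'$ for each $h\in\Hom_R(E,S)$.

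If $K'\not\subseteq L$, some automorphism $\tau$ of $LK'$ over $L$ restricts to a nontrivial element of $G$. Applying $\tau$ to the identity $h=\sum h(\xi_g)g$ gives $h(\xi_\tau)=\tau(h(\xi_1))$. As $R$ is strictly Henselian, $S'$ is local and $\tau$ acts trivially on its residue field. Hence $I_S(\xi_1-\xi_\tau)$ lies in the maximal ideal of $S'$. But the inclusion $E\subseteq R^+$ sends $\xi_1-\xi_\tau$ to $1$. This contradicts Theorem~\ref{theorem:main}, applied to a valuation centered at that maximal ideal.
\end{proof}

Auslander \cite{Au} and Esnault \cite{Es} proved that normal complex surface singularities of finite Cohen-Macaulay type are quotient singularities. In positive characteristic, Artin \cite{Ar} showed, using their classification, that rational double points have smooth finite covers. Hara and Ohkawa \cite{HO} proved that a two-dimensional normal graded ring with FFRT is log terminal, provided that $p$ divides no denominator of the defining $\QQ$-divisor. The hypersurface $x^2+y^3=z^p$ shows that this proviso is needed. The following requires neither a grading nor a condition on $p$. The passage to a frame bundle, followed by slicing, is borrowed from the theory of quotient stacks; compare \cite{KV}.

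\begin{theorem}
\label{theorem:surface}
Let $(R,\frakm)$ be a complete normal local domain of dimension two and positive characteristic, with algebraically closed residue field $\FF$. If $R$ has FFRT, then it has a module-finite extension isomorphic to $\FF[[x,y]]$.
\end{theorem}

\begin{proof}
The ring $S$ is local; let $\frakn$ be its maximal ideal. Let $U$ and $U'$ be the punctured spectra of $R$ and $S$. We first prove that each vector bundle on $U$ becomes trivial on $U'$. It suffices to show that $\Hom_R(E,S)$ is a free $S$-module for each finitely generated reflexive $R$-module $E$.

By the Cohen-Gabber theorem \cite{KS}, $R$ is module-finite and generically separable over a power series ring $A$. Clearing denominators in the separability idempotent gives an element $\sum a_i\otimes b_i$ of $R\otimes_AR$ that is annihilated by the kernel of the multiplication map, with $c\colonequals\sum a_ib_i\neq0$. A finitely generated reflexive $R$-module $Q$ is free over $A$. The map $z\mapsto\sum a_i\otimes b_iz$ thus factors $c\id_Q$ through the free $R$-module $R\otimes_AQ$.

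Apply this over $R^{1/q}$ to the reflexive module $\Hom_R(E,R^{1/q})$. Writing $E^\vee$ for the dual of $E$, we obtain $h_i\in\Hom_R(E,R^{1/q})$ and $h'_i\in\Hom_R(E^\vee,R^{1/q})$ with
\[
c^{1/q}\id\ =\ \sum h_i\otimes h'_i,
\]
where $\Hom_R(E,\Kbar)$ and $\Hom_R(E^\vee,\Kbar)$ are viewed as dual vector spaces, of dimension $n$ say. Let $v$ be a valuation on $S$ with center $\frakn$. By the Cauchy-Binet formula, after renumbering,
\[
v\Big(\det\big(\langle h_i,h'_j\rangle\big)_{1\le i,j\le n}\Big)\ \le\ n\,v(c)/q.
\]
The determinant is linear in each of its $2n$ arguments. By Theorem~\ref{theorem:main}, we may replace these, one at a time, by elements of $\Hom_R(E,S)$ and $\Hom_R(E^\vee,S)$ without increasing its value. The pairing of these two modules takes values in $S$, as is checked at height one primes. For $q$ large, $nv(c)/q<v(\frakn)$, so the determinant is now a unit of $S$. By Cramer's rule, $h_1,\dots,h_n$ is a basis of $\Hom_R(E,S)$.

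Next, the $R$-module $S$ defines a vector bundle on $U$, of rank $r$ say. Let $P\to U$ be its frame bundle, which is a torsor under the group $G\colonequals\mathrm{GL}_r$ over $\FF$. Set $P'\colonequals P\times_UU'$, and let $B$ and $B'$ be the rings of global functions on $P$ and $P'$. The pushforward of $\calO_{P'}$ to $P$ is the pullback of the bundle $S$, and so is trivial. Hence $B'$ is a free $B$-module of rank $r$. By the first part of the proof, the torsor $P'\to U'$ is trivial, so
\[
B'\ \cong\ S\otimes_\FF\FF[G].
\]
By the Artin-Tate lemma, $B$ is a finitely generated $R$-algebra. For each vector bundle $\calE$ on $U$, the module $H^0(P,\calE_P)\otimes_BB'\cong H^0(P',\calE_{P'})$ is free of finite rank over $B'$. By faithful flatness, $H^0(P,\calE_P)$ is a projective $B$-module.

Set $I\colonequals B\cap\frakn B'$, which is the radical of $\frakm B$. Then $B/I$ is a $G$-stable subring of $\FF[G]$ over which $\FF[G]$ is module-finite. So $\Spec B/I$ is a variety of dimension $r^2$ on which $G$ acts transitively, and it is therefore smooth. Choose a finite-dimensional $G$-submodule $V\subseteq I$ that generates $I$. The kernel of the equivariant surjection $V\otimes_\FF\calO_P\to\calO_P$ descends to a vector bundle $\calE$ on $U$. Taking global sections gives a projective resolution
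\[
0\to H^0(P,\calE_P)\to V\otimes_\FF B\to B\to B/I\to0.
\]
Let $\frakp$ be a maximal ideal of $B$ containing $I$. Its residue field has finite projective dimension over $(B/I)_\frakp$, and hence over $B_\frakp$. Thus $B_\frakp$ is regular. It has dimension $r^2+2$, as do the local rings of $B'$ above it.

Lift a regular system of parameters of $(B/I)_\frakp$ to elements $z_1,\dots,z_{r^2}$ of $B_\frakp$. The completion of $B_\frakp/(z_1,\dots,z_{r^2})$ is a regular local ring of dimension two, with residue field $\FF$, in which $\frakm$ generates an ideal of finite colength. It is thus module-finite over the complete ring $R$, and the map from $R$ is injective for reasons of dimension.
\end{proof}

The theorem does not extend to higher dimension:

\begin{example}
The Segre product $\FF[x,y]\segre\FF[u,v]$ has FFRT, and its completion at the homogeneous maximal ideal has class group $\ZZ$. By taking norms, a complete normal local domain with a regular module-finite extension has torsion class group.
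\end{example}

\section{Large characteristic}

Let $R$ now be a normal graded domain, finitely generated over a field of characteristic zero, whose reductions $R_p$ have FFRT for a dense set of primes $p$. Singh and Watanabe ask whether $R$ is Cohen-Macaulay, and whether it is $F$-regular, \cite[Questions~5.5 and~5.6]{SW}. A trace argument shows where any counterexample must come from:

\begin{proposition}
Let $(A,\frakm)$ be a complete $F$-finite normal local domain with FFRT. If no indecomposable summand of any $A^{1/q}$ has rank divisible by $p$, then $A$ is strongly $F$-regular.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lemma:M} to $A$. Let $J$ be the Jacobson radical of $\Lambda\colonequals\End_A(M)$, and choose $k$ with $J^k\subseteq\frakm\Lambda$. Fix a nonzero $c\in A$. If $\psi_wc\phi_{w'}\in J$ for all words of length $e$, then $c^k\in\frakm^{[q]}$, as in the proof of~\eqref{equation:bracket}. This fails for $e\gg0$. By the Krull-Schmidt theorem, there is then an indecomposable summand $M_0$ of $M$, with maps $\alpha\colon M_0\to F^e_*M$ and $\beta\colon F^e_*M\to M_0$ such that $\beta c\alpha=\id$. Since $A$ is normal, $a\mapsto\operatorname{trace}(\beta a\alpha)$ is an $A$-linear map $F^e_*A\to A$. It sends $c$ to the rank of $M_0$, which is a unit. The existence of such a map for each $c$ is equivalent to strong $F$-regularity.
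\end{proof}

In particular, if the indecomposable Frobenius summands of $R_p$ have rank less than $p$ for a dense set of these primes, then $R$ has dense $F$-regular type, and is Cohen-Macaulay. Without a bound on the ranks, the results of the preceding sections apply to the reductions $R_p$, but we have no control on how the degree of $S$ varies with $p$. Finite generation of symbolic Rees algebras does not in general lift to characteristic zero, by Goto, Nishida, and Watanabe \cite{GNW}. This leaves the following:

\begin{question}
If $R$ has dense FFRT type, can the extensions of the rings $R_p$ in Theorem~\ref{theorem:main} be chosen to have bounded degree?
\end{question}

If so, the field trace would split these extensions for large $p$, and Theorem~\ref{theorem:tight} would show that $R$ has dense $F$-regular type.

\end{document}
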